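\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[lemma]{Question}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\chr}{char}
\newcommand{\FT}{\mathrm{FT}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\slN}{\mathfrak{sl}_N}

\begin{document}
\parindent0em
\setlength\parskip{.1cm}
\title{$S$-invariants from $\slN$-link homology and homotopy $4$-spheres}
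\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the slice genus bounds from $\slN$-link homology remain valid in the double of every $2$-handlebody whose second homology vanishes over the ground field. This holds for all $N$, all separable polynomials and all characteristics. Hence these invariants cannot detect an exotic $4$-sphere that has no $1$-handles, has no $3$-handles, or comes from a balanced presentation of the trivial group. They vanish on knots sharing a $0$-surgery with a ribbon knot and, in characteristic different from $2$, on strongly negative amphichiral knots.
\end{abstract}

\maketitle

\section{Introduction}

Freedman, Gompf, Morrison and Walker \cite{FGMW} proposed to disprove the smooth $4$-dimensional Poincar\'e conjecture by finding a knot that is slice in a homotopy $4$-sphere and has non-zero Rasmussen invariant \cite{Ras1}. One source of candidates is homotopy spheres without $1$-handles. Another, due to Manolescu--Piccirillo \cite{MP} and explored on a large scale by Dunfield--Gong \cite{DG}, is knots that share a $0$-surgery with a ribbon knot. For Rasmussen's invariant the strategy is known to fail for Gluck twists \cite{MMSW} and for certain $0$-surgery pairs \cite{Nak}; see \cite{Man} for a survey.

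For $N\geq 3$, $\slN$-link homology offers many more slice obstructions. They were introduced by Lobb \cite{Lob} and Wu \cite{Wu}. Lewark--Lobb \cite{LL} showed that they depend on a choice of polynomial and need not be additive. Sch\"utz \cite{Sch} showed that for $N=3$ they also depend on the characteristic, and found knots on which they are non-zero although all Rasmussen invariants vanish. One could therefore hope that one of them detects an exotic sphere. We show that none of them does so for either source of candidates.

Let $\F$ be a field and $f(X)=\prod_{c=1}^N(X-a_ch)$ with distinct $a_c\in\F$. Every separable polynomial has this form after homogenizing and extending the field. Modulo torsion, the equivariant $\slN$-link homology of a knot $K$ is $\bigoplus_i q^{j_i}\F[h]$ with $j_1\leq\dots\leq j_N$. We put
\[
s_f^i(K)=j_i-(2i-N-1).
\]
For $N=2$ these are Rasmussen's invariant. For $N=3$ they are the numbers $s'_f,s''_f,s'''_f$ of \cite{Sch}, and they include $2s^p_{\mathfrak{sl}_3}$.

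All manifolds are smooth and oriented. A \emph{$2$-handlebody} $W$ is a compact connected $4$-manifold built from handles of index at most $2$, and $DW$ is its double. A knot $K$ \emph{bounds a surface of genus $g$ in} a $4$-manifold if it lies on the boundary of an embedded $4$-ball and bounds a connected surface of genus $g$ outside that ball.

\begin{theorem}\label{thm:main}
Let $N\geq2$, let $W$ be a $2$-handlebody with $H_2(W;\F)=0$, and let $K$ bound a surface of genus $g$ in $DW$.
\begin{enumerate}
\item We have $|s^i_f(K)|\leq 2(N-1)g$ for all $f$ and $i$.
\item If $g=0$, the equivariant complex of $K$ contains that of the unknot as a direct summand, as a complex of graded modules over the homology of the unknot. This also holds over $\F[\rho_1,\dots,\rho_N]$ with $f=\prod_c(X-\rho_c)$.
\end{enumerate}
\end{theorem}

There is no condition on $\partial W$ or on $\pi_1(W)$. To our knowledge no bound of this kind was known for $N\geq3$.

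\begin{corollary}\label{cor:spheres}
Let $X$ be a homotopy $4$-sphere that has a handle decomposition without $1$-handles, or one without $3$-handles, or is the double of a contractible $2$-handlebody. Then the conclusions of Theorem \ref{thm:main} hold for surfaces in $X$, over every field.
\end{corollary}

The doubles are the homotopy spheres associated with balanced presentations of the trivial group, including potential counterexamples to the Andrews--Curtis conjecture.

\begin{corollary}\label{cor:knots}
All $s^i_f(K)$ vanish in each of the following cases.
\begin{enumerate}
\item The $0$-surgery on $K$ is diffeomorphic to the $0$-surgery on a ribbon knot.
\item $K$ is a component of an $n$-component link whose $0$-surgery is $\#^nS^1\times S^2$.
\item $\chr\F\neq2$, and $K$ is a strongly negative amphichiral knot, or a satellite of one whose pattern is slice in $S^3$.
\end{enumerate}
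\end{corollary}

Case (3) is not formal even for $K$ itself, because the $s^i_f$ are not homomorphisms when $N\geq3$.

A surface in $DW$ gives a cobordism in $S^3\times[0,1]$ from a cable of the attaching link to $K$, and we may twist this cable at the $1$-handles as often as we like. Both observations are familiar from \cite{Roz,MMSW,MN,RW}. It then suffices to show that a highly twisted cable has a non-torsion class in the same degree as the generator for the unlink. Such a class is easy to find after raising the framings of the $2$-handles. The new point, Theorem \ref{thm:twist}, is that twisting at the $1$-handles can replace this.

The reason is best seen in the Hilbert scheme picture of \cite{GNR,GH}. Infinite twisting of a bundle of strands restricts to an affine chart whose points are monic polynomials. If the $i$-th cable carries the polynomial $P_i$, then the $j$-th $1$-handle carries $\prod_iP_i^{M_{ij}}$, where $M$ is the matrix of the cellular boundary map. When $H_2(W;\F)=0$, the $P_i$ can be recovered polynomially from these products. The proof itself uses no algebraic geometry beyond the computation of the full twist by Gorsky--Hogancamp \cite{GH}. It also uses the idea of eigenmaps from Elias--Hogancamp \cite{EH}. A Floer-theoretic analogue is the work of Daemi, Lidman, Vela-Vick and Wong on ribbon homology cobordisms \cite{DLVW}.

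\section{Generalities on $\slN$-link homology}\label{sec:gen}

From now on $R$ is a polynomial ring over $\F$ in finitely many variables of degree $2$, and $\rho_1,\dots,\rho_N\in R$ are distinct linear forms. We set $f=\prod_c(X-\rho_c)$ and $A=R[X]/(f)$, and write $\K$ for the fraction field of $R$.

We use the webs and foams of \cite{QR,RoW}, which are defined over $\Z$, with equivariant parameters $\rho_c$. For $N=2,3$ this recovers the theories of Bar-Natan and Mackaay--Vaz \cite{BHPW,LQR}. Edges have labels at most $N$, and those labelled $1$ are \emph{thin}. A dot on a thin edge has degree $2$. We write $t$ and $q$ for the shifts in homological and quantum degree. The facts in the next two subsections are standard \cite{QR,RsW,ETW}.

\subsection{Crossings}\label{sub:cross}
Let $m=\min(k,l)$. The complex of a positive crossing of strands labelled $k$ and $l$ has chain objects
\begin{equation}\label{eq:rickard}
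(t^{-1}q)^{kl-m+i}\,W_i,\qquad 0\leq i\leq m.
\end{equation}
Here $W_0$ is the ladder with one rung, and for $i>0$ the web $W_i$ factors through two strands labelled $k+l-m+i$ and $m-i$. A negative crossing has the dual complex. For thin strands, \eqref{eq:rickard} is the unzip map from the dumbbell web to the identity web $\one$. By the square relation, the composite of the two webs $W_0$ of a double crossing is the sum of the identity and of webs that factor like the $W_i$ with $i>0$.

These complexes are invariant under the second and third Reidemeister moves, and under sliding a vertex past a strand. A positive crossing of two thin edges next to their common vertex can be removed at the cost of a shift $t^{-1}q^2$.

We use two normalizations. Shifting a thin link diagram of writhe $w$ by $q^{(N-1)w}$ gives the link invariant $C(L)$, with homology $H(L)$, in the conventions of \cite{Sch}. The unknot has complex $q^{1-N}A$. In the \emph{framed normalization} we instead shift each crossing of sign $\pm$ by $(tq^{-1})^{\pm kl(N-1)/N}$. Vertices still slide without shift, and the two normalizations agree on thin diagrams of writhe $0$. In the framed normalization, a crossing involving a strand labelled $N$ is a single unshifted web, the same for both signs. Such crossings can therefore be changed freely, and a component labelled $N$ can be erased.

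\subsection{Colorings}\label{sub:col}
A \emph{coloring} of a link or braid assigns one of $1,\dots,N$ to each component. Over $\K$ a coloring $o$ determines an idempotent $e_o$, on whose image a dot on a strand of color $c$ acts as $\rho_c$. The following statements only use that the differences of the $\rho_c$ are invertible; compare \cite[\S5]{Sch}.

The space $H(L)\otimes\K$ is a sum of one-dimensional summands, one for each coloring, so a class has a \emph{component} at each coloring. For a pure braid, the $o$-summand of its complex is a shift of $e_o\one$, with a contribution $t^{\mp1}$ from each crossing of sign $\pm$ between different colors. The endomorphisms of $e_o\one$ are $\K$. A web with colored boundary vanishes over $\K$ exactly if the coloring does not extend to an admissible coloring of its edges by subsets of $\{1,\dots,N\}$.

A link cobordism $\Sigma$ without closed components induces a map of degree $q^{-(N-1)\chi(\Sigma)}$. Its entry between two colorings is non-zero exactly if they extend to a coloring of the components of $\Sigma$. Finally, the complex of the mirror image of a knot is $\Hom_R(C(K),R)$, compatibly with the action of $A$ at a basepoint.

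\subsection{The $y$-deformation}
We recall the deformation of Batson--Seed \cite{BS}, in the form of \cite{GH}. For a thin diagram take a variable $y_J$ of degree $t^2q^{-2}$ for each component $J$. At a crossing of $J$ and $J'$, add to the zip or unzip differential the map in the opposite direction, multiplied by $\pm(y_J-y_{J'})$. The sign is chosen so that the new differential squares to $\sum y\,(x_{\rm out}-x_{\rm in})$, summed over the two strands, where $x$ denotes a dot.

For a tangle this gives a curved complex. For a link the curvatures cancel and we get a complex over $R[y]$, with homology $H^y(L)$. Setting $y=0$ recovers $C(L)$. The added maps are also homotopies that move a dot through a crossing, so the action of a dot on $H^y(L)$ depends only on its component.

\begin{lemma}\label{lm:y}
\begin{enumerate}
\item Consider a finitely generated graded free complex over $R[y]$. If its reduction at $y=0$ has no homology in homological degrees below $d$, then neither has the complex.
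\item The Reidemeister equivalences lift to quasi-isomorphisms of the deformed complexes.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), filter by powers of $y$. This filtration is finite in each homological degree. For (2), the two local complexes have the same curvature. At $y=0$ their morphism complex is the complex of an unlink, so its homology lies in homological degree $0$. The obstruction to extending the equivalence to order $j\geq1$ in $y$ lies in degree $1-2j$, and so vanishes. Now apply (1) to the cone.
\end{proof}

\section{The full twist}

Let $\FT$ be the complex of the positive full twist braid on $n$ thin strands. Our aim is the following statement, together with a supply of maps $\one\to\FT$.

\begin{proposition}\label{prp:free}
For $l\geq0$, the $R$-module $H^y(T(n,nl))$ is free.
\end{proposition}

Let $S=R[x_1,\dots,x_n]$. There is a monoidal functor $\Phi$ from Bott--Samelson bimodules over $S$ to webs and foams \cite{EK,MV,QR}; see \cite{Kra} for bimodules over $\Z$. It sends $B_i$ to the $i$-th dumbbell web, which we also call $B_i$, and $x_i$ to a dot. It sends Rouquier complexes and their $y$-deformations to the complexes above. Up to a shift, $\Hom(\one,\Phi B)$ is the state space of the closure of $\Phi B$.

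\begin{lemma}\label{lm:acyclic}
Let $M^0\to\dots\to M^n$ be a complex of graded free $S$-modules, bounded below in degree, on which each $f(x_i)$ is null-homotopic. Then it is exact except at $M^n$, and its homology there is free over $R$.
\end{lemma}

\begin{proof}
The $f(x_i)$ form a regular sequence. Dividing by them one at a time gives a surjection $H^{j-n}(M/(f(x_1),\dots,f(x_n)))\to H^j(M)$. Hence $H^j(M)=0$ for $j<n$. The same argument applies to $M\otimes_R\F$, so $\mathrm{Tor}_1^R(H^n(M),\F)=0$.
\end{proof}

The next lemma is a version, valid in every characteristic, of Rasmussen's comparison between HOMFLY-PT and $\slN$-link homology \cite{Ras2}.

\begin{lemma}\label{lm:resolution}
For Bott--Samelson bimodules $B$ there is a natural exact sequence of $S$-modules
\[
0\to\HH_0(B)\xrightarrow{\omega}\cdots\xrightarrow{\omega}\HH_n(B)=\Hom(S,B)\xrightarrow{\Phi}\Hom(\one,\Phi B)\to0.
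\]
Each $f(x_i)$ is naturally null-homotopic on the complex $(\HH_*(B),\omega)$.
\end{lemma}

\begin{proof}
Write $x_i$ and $x_i'$ for the two actions on $B$. Then $\HH_*(B)$ is the homology of $B\otimes\Lambda(\xi_1,\dots,\xi_n)$ with differential $\partial=\sum(x_i-x_i')\,\partial/\partial\xi_i$. The elementary and complete symmetric polynomials satisfy
\[
\textstyle\sum_ix_i^m\,dx_i=\sum_k(-1)^{k-1}\mathsf h_{m+1-k}\,d\mathsf e_k .
\]
So there are symmetric $u_k$ with $\sum_if(x_i)\,dx_i=\sum_ku_k\,d\mathsf e_k$. Choose homogeneous $g_i$ with
\[
\textstyle\sum_ku_k(x)\bigl(\mathsf e_k(x)-\mathsf e_k(x')\bigr)=\sum_ig_i(x,x')(x_i-x_i').
\]
Then $g_i(x,x)=f(x_i)$. The left side acts as zero on $B$, so multiplication by $\omega=\sum g_i\xi_i$ induces a differential on $\HH_*(B)$. The operator $\partial/\partial\xi_i$ also acts on $\HH_*(B)$, and its anticommutator with $\omega$ is $f(x_i)$.

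We claim the following.
\begin{enumerate}
\item[(a)] $\HH_*(B)$ is free over the symmetric polynomials, also when formed over $\Z$.
\item[(b)] $\Phi\colon\Hom(S,B)\to\Hom(\one,\Phi B)$ is onto.
\item[(c)] The graded Euler characteristic of $(\HH_*(B)\otimes_R\F,\omega)$, which depends only on the Poincar\'e series of $\HH_*(B)$, evaluates at $q=1$ to plus or minus the rank of $\Hom(\one,\Phi B)$. The sign depends only on $n$.
\end{enumerate}
These claims are unchanged by cyclically rotating the word that defines $B$. For (b) this uses that $B_i$ is self-adjoint. Up to shifts we have
\[
B_iB_i\cong B_i\oplus B_i,\qquad B_iB_{i+1}B_i\oplus B_{i+1}\cong B_{i+1}B_iB_{i+1}\oplus B_i,
\]
and distant letters commute. Any word can be brought, by braid moves and rotations, to one that contains a square or has distinct letters \cite{GP}. By induction on the length we may thus assume that the letters are distinct.

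Now close the strands one at a time from the right. If the last strand meets no dumbbell, it contributes to $\HH_*$ a polynomial generator and an exterior generator of degree $2$. If it meets one, it contributes a polynomial generator and an exterior generator of degree $4$. Since $\omega$ has degree $2N+2$, the corresponding factors in (c) are $N$ and $N-1$. On the foam side the same factors occur, with bases given by dots on the identity and on the zip. This proves the claims.

By (a), $\HH_*(B)$ is a maximal Cohen--Macaulay $S$-module, hence free. By Lemma \ref{lm:acyclic} the complex is exact except at $\HH_n(B)$, and the cokernel $Q$ there is free over $R$.

Let $v\in\HH_{n-1}(B)$. For every $\psi\colon B\to S$, naturality gives
\[
\psi\circ\omega v\in\omega\HH_{n-1}(S)=(f(x_1),\dots,f(x_n)),
\]
and $\Phi$ kills this ideal. By (b) and adjunction, the maps $\Phi\psi$ span $\Hom(\Phi B,\one)$. The pairing on state spaces is non-degenerate, so $\Phi(\omega v)=0$. Thus $\Phi$ induces a surjection $Q\to\Hom(\one,\Phi B)$ between free modules, and these have equal rank by (c).
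\end{proof}

Let $\mathbf M_l$ be the $y$-deformed HOMFLY-PT homology of $T(n,nl)$ over $\Z$. It is the homology of the complex obtained by applying $\HH$ to the deformed Rouquier complex of $\FT^l$. We have $\mathbf M_0=\Z[x,y,\theta]$ with odd variables $\theta_i$.

The \emph{splitting map} $\Psi\colon\FT^l\to\one$ of \cite{GH} is a composite of crossing changes. Each is the identity on $B_i$ and multiplication by some $y_j-y_k$ on $\one$. So $\Psi$ is defined over $\Z$, has the degree of $V^l$ with $V=\prod_{j<k}(y_j-y_k)$, and becomes an equivalence when $V$ is inverted. We quote two results.
\begin{itemize}
\item At $y=0$, the HOMFLY-PT homology of $T(n,nl)$ is free abelian and lies in even homological degrees \cite[\S1.1]{HM}.
\item Over $\Q$, the map $\Psi$ identifies $\mathbf M_l$ with $\mathcal J^l$. Here $\mathcal J\subset\Q[x,y,\theta]$ is the ideal generated by the elements that are alternating under simultaneous permutation of the three sets of variables \cite{GH}.
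\end{itemize}

\begin{lemma}\label{lm:integral}
The map $\Psi$ identifies $\mathbf M_l$ with $\mathcal J^l\cap\Z[x,y,\theta]$. This module is free over $\Z[x]$.
\end{lemma}

\begin{proof}
By parity, the spectral sequence of the $y$-adic filtration degenerates. So $\mathbf M_l$ is free over $\Z[y]$, and $\Psi$ is injective. An element of $\mathcal J^l\cap\Z[x,y,\theta]$ lies in both $\mathbf M_l\otimes\Q$ and $\mathbf M_l[V^{-1}]$, hence in $\mathbf M_l$ by Gauss's lemma. The intersection is invariant under exchanging $x$ and $y$, so it is also free over $\Z[x]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:free}]
Apply Lemma \ref{lm:resolution} to the terms of the deformed Rouquier complex. The resulting double complex gives a spectral sequence from $(\mathbf M_l\otimes R,\omega)$ to $H^y(T(n,nl))$. By Lemmas \ref{lm:integral} and \ref{lm:acyclic}, the next page is free over $R$ and lies in a single Hochschild degree.
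\end{proof}

\section{Eigenmaps}\label{sec:eigen}

For a set $\cS$ of $n$ monomials in two variables, let $\Delta_\cS$ be the determinant of their values at the points $(x_i,y_i)$. It is alternating. By Lemma \ref{lm:integral} and the functor $\Phi$, there is a closed morphism of deformed complexes
\[
\sigma_\cS\colon\one\to\FT\qquad\text{with}\qquad\Psi\circ\sigma_\cS\simeq\Delta_\cS .
\]
All partitions and compositions of $n$ will have parts at most $N$. For a partition $\lambda$, let $\sigma_\lambda$ and $\Delta_\lambda$ correspond to the set $\{X^kY^l\mid k<\lambda_{l+1}\}$. Then $\sigma_\lambda$ has degree
\begin{equation}\label{eq:deg}
(t^{-1}q)^{n(n-1)-2\mathsf n(\lambda)}\,q^{\sum\lambda_i(\lambda_i-1)},\qquad \mathsf n(\lambda)=\sum_{i<j}\min(\lambda_i,\lambda_j).
\end{equation}
Order partitions lexicographically and let $\lambda_0=(N,\dots,N,*)$ be the largest. It is the unique minimum of $\mathsf n$. Put $a=\sigma_{\lambda_0}$, and let $G$ be the shift of $\FT$ for which $a\colon\one\to G$ has degree zero. Every other $\sigma_\lambda\colon\one\to G$ has positive even homological degree.

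\subsection{Values on colorings}
The \emph{type} of a coloring of the $n$ strands is the partition conjugate to the multiplicities of the colors. If $n=Nr$, a coloring of type $\lambda_0$ uses every color $r$ times, and we call it \emph{balanced}. For a balanced coloring $o$ there is a unique polynomial
\[
P(o)=Y^r+\sum_{k<N,\;l<r}p_{kl}(o)X^kY^l,\qquad p_{kl}(o)\in\K[y],
\]
whose value at $X=\rho_c$ is $\prod_{o(i)=c}(Y-y_i)$ for every $c$.

\begin{lemma}\label{lm:values}
Work over $\K$.
\begin{enumerate}
\item If $o$ has type $\lambda$, then at $y=0$ the map $\sigma_\lambda$ is a homotopy equivalence between the $o$-summands.
\item Let $n=Nr$. If $o$ is not balanced, then $ae_o\simeq0$. If $o$ is balanced, then $\sigma_\cS e_o\simeq\pi_\cS(o)\,ae_o$. Here $\pi_\cS$ is a polynomial over $R$ in the $p_{kl}$ that does not depend on $o$. Each $p_{kl}$ is of the form $\pm\pi_\cS$.
\end{enumerate}
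\end{lemma}

\begin{proof}
Let $o$ have type $\lambda$, and let $d$ be the number of pairs of strands with different colors. By \S\ref{sub:col}, the homotopy classes of deformed morphisms $e_o\one\to\FT$ form a free $\K[y]$-module of rank one, generated in homological degree $-2d$.

Number the colors by decreasing multiplicity, and replace $X^k$ by $\prod_{c\leq k}(X-\rho_c)$ in the determinant $\Delta_\lambda(o)$. It becomes block triangular. So it is a non-zero multiple of the product of the $y_i-y_j$ over pairs of strands with equal color. Hence $\sigma_\lambda e_o$ is non-zero and has homological degree $-2d$, so it is a generator. This gives (1), and shows that $\Psi$ is injective on this module. Relations among the $\sigma_\cS e_o$ can therefore be checked on the $\Delta_\cS(o)$.

If $o$ is not balanced, some color occurs more than $r$ times. The corresponding rows of $\Delta_{\lambda_0}(o)$ are dependent, so $ae_o\simeq0$.

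If $o$ is balanced, all points $(x_i,y_i)$ satisfy $f=P(o)=0$. Modulo these equations, every monomial is a combination of the $X^kY^l$ with $k<N$ and $l<r$, and the coefficients are universal polynomials over $R$ in the $p_{kl}$. So $\Delta_\cS(o)=\pi_\cS(o)\Delta_{\lambda_0}(o)$. Replacing the monomial $X^kY^l$ by $Y^r$ gives $\pi_\cS=\pm p_{kl}$.
\end{proof}

\subsection{A filtration}
In this subsection $y=0$. Let $\cK_n$ be the bounded homotopy category of the Karoubi envelope of the category of upward webs with $n$ thin ends at top and bottom. The Karoubi envelope is Krull--Schmidt, and $E\otimes E'$ stacks $E$ on top of $E'$. By the digon and square relations, every web is a summand of a sum of products of the $B_i$. So the complexes of braids generate $\cK_n$ as a thick subcategory. Thick subcategories are always closed under $q$-shifts, and ideals are two-sided.

For a composition $\nu$, let $\nu^+$ be the associated partition. Let $D_\nu$ be the web that splits strands labelled $\nu$ into $n$ thin strands, and let $B_\nu=D_\nu\otimes D_\nu^\vee$, with $D_\nu^\vee$ the merging web. Write $\cI_\lambda$ and $\cI_{>\lambda}$ for the thick ideals generated by the $B_\nu$ with $\nu^+\geq\lambda$ and $\nu^+>\lambda$. By the digon relation, a web that factors through $\nu$ lies in $\cI_{\nu^+}$. Note that $\cI_{(1^n)}=\cK_n$ and $\cI_{>\lambda_0}=0$.

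The next result is the form of the diagonalization theorem of \cite{EH} that we need. We give a proof that works over every field.

\begin{proposition}\label{prp:eigen}
For $E\in\cI_\lambda$, both $\Cone(\sigma_\lambda)\otimes E$ and $E\otimes\Cone(\sigma_\lambda)$ lie in $\cI_{>\lambda}$.
\end{proposition}

\begin{proof}
We treat the first product; the second is symmetric. Call $\sigma\colon\one\to\FT$ a \emph{$\lambda$-map} if it has degree \eqref{eq:deg} and is an equivalence on every coloring of type $\lambda$. By Lemma \ref{lm:values}, $\sigma_\lambda$ is one. Since the full twist is central, a conjugate of a $\lambda$-map by a braid is a $\lambda$-map. Braids generate $\cK_n$, so it suffices to show $\Cone(\sigma)\otimes B_\nu\in\cI_{>\lambda}$ for every $\lambda$-map $\sigma$ and every $\nu$ with $\nu^+=\lambda$.

Call a web \emph{higher} if it factors through some $\mu$ with $\mu^+>\lambda$. Sliding and untwisting vertices gives
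\[
\FT\otimes D_\nu\simeq(t^{-1}q^2)^{\sum\nu_i(\nu_i-1)}D_\nu\otimes\FT_\nu,
\]
where $\FT_\nu$ is the full twist braid on the strands labelled $\nu$. Write this braid as a product of the palindromes $s_j\cdots s_1s_1\cdots s_j$. By \eqref{eq:rickard}, all its chain objects are higher except the top one, which is a product of webs $W_0$. Cancelling each palindrome from the middle shows that this product is the identity plus higher webs. The identity carries the shift $(t^{-1}q)^{2\sum_{i<j}\nu_i\nu_j-2\mathsf n(\lambda)}$.

So $\FT\otimes D_\nu$ is equivalent to a complex of higher webs and one copy of $D_\nu$, and that copy sits exactly in degree \eqref{eq:deg}. The endomorphisms of $D_\nu$ are generated by dots, so the component of $\sigma\otimes D_\nu$ into this copy is a scalar.

Color the strand labelled $\nu_i$ by $\{1,\dots,\nu_i\}$, and extend this over $D_\nu$. The thin strands get a coloring of type $\lambda$. Strands labelled $\mu$ can carry these colors only if $\mu^+$ is dominated by $\lambda$, so all higher webs vanish on this coloring. As $\sigma$ is an equivalence there, the scalar is non-zero. Gaussian elimination now leaves only higher webs in $\Cone(\sigma)\otimes D_\nu$.
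\end{proof}

Call an object \emph{maximal} if it is a summand of a sum of webs that factor through compositions $\nu$ with $\nu^+=\lambda_0$. By Proposition \ref{prp:eigen}, tensoring with $\Cone(a)$ on either side annihilates maximal objects. The following is a form of the stabilization of powers of the full twist \cite{Roz,Cau}.

\begin{corollary}\label{cor:stable}
The complexes $G^l$, $l\geq0$, are equivalent to complexes that are uniformly bounded below and whose chain objects in degrees below $\kappa(l)$ are maximal, where $\kappa(l)\to\infty$.
\end{corollary}

\begin{proof}
We prove this for $G^l\otimes E$ with $E\in\cI_\lambda$, by descending induction on $\lambda$. For $\lambda=\lambda_0$ we have $G^l\otimes E\simeq E$, and the minimal complex of $E$ consists of maximal objects. Otherwise let $d>0$ be the homological degree of $\sigma_\lambda\colon\one\to G$, and let $E'=\Cone(\sigma_\lambda)\otimes E\in\cI_{>\lambda}$. Up to $q$-shifts, $G^l\otimes E$ is an iterated extension of $t^{ld}E$ and the objects $t^{id}G^{l-1-i}\otimes E'$ with $0\leq i<l$. For large $l$, either $i$ or $l-1-i$ is large, and the claim follows.
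\end{proof}

Finally we identify $G$. If $N$ divides $n$, then $G$ is the complex, in the framed normalization, of the framed full twist, that is, of the $n$-cable of a positive curl. If $n\equiv1\bmod N$, the same holds once the framing of one strand is left unchanged. Indeed, these complexes are shifts of $\FT$, and they fix $D_{\lambda_0}$ because crossings with strands labelled $N$ can be changed freely. So does $G$, by Proposition \ref{prp:eigen}.

\section{Twisting cables}\label{sec:twist}

Let $\gamma=\gamma_1\cup\dots\cup\gamma_u$ be an oriented framed link, and let $\delta$ be an oriented $0$-framed unlink in its complement. Let $\eta_1,\dots,\eta_v$ be disjoint discs that miss $\delta$ and meet $\gamma$ transversely, with all intersections positive. Put $M_{ij}=|\gamma_i\cap\eta_j|$, and discard any disc that misses $\gamma$.

Fix integers $r_i\geq1$. Let $L_k$ be obtained by giving $\gamma$ $k$ positive full twists along each disc, replacing $\gamma_i$ by $Nr_i$ parallel copies, and adding $\delta$. Let $\ell$ be its number of components. A coloring of $L_k$ is \emph{balanced} if it is balanced on the copies of each $\gamma_i$. We use the framed normalization throughout this section.

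\begin{theorem}\label{thm:twist}
Suppose that $M$ has rank $u$ over $\F$. For all large $k$, the homology of $L_k$ contains a class of degree $t^0q^{-(N-1)\ell}$ whose component at every balanced coloring is non-zero.
\end{theorem}

\subsection{Boxes}
Choose a blackboard framed diagram of $\gamma\cup\delta$ in which each disc is a segment crossed upwards by $\gamma$. We place disjoint boxes in it, with all strands running upwards:
\begin{itemize}
\item a \emph{disc box} at each $\eta_j$;
\item a \emph{crossing box} on the two outgoing strands of each crossing that involves $\gamma$;
\item a \emph{framing box} on each strand of $\gamma$ directly below a disc box or a crossing box.
\end{itemize}
Make every crossing that carries a box negative, add many negative curls to each $\gamma_i$, and then pass to the cable. The number of strands in each box is now $0$ or $1$ modulo $N$. For a vector $\kk$ of non-negative integers, let $L(\kk)$ be the link obtained by inserting $G^{k_b}$ in each box $b$.

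A twist in a crossing box changes the crossing, and a twist in a framing box raises the framing. So, if enough curls were added, there are vectors $\kk^1$ and $\kk^0$ such that $L(\kk^1)=L_0$ and $L(\kk^0)$ is a $0$-framed unlink. For the latter, make $\gamma$ descending and put $\delta$ above it.

Let $\cK$ be the analogue of $\cK_n$ for the union of all boxes. Inserting $E\in\cK$ into the diagram gives homology groups $H(E)$. Likewise we get $H^y(E)$ for iterated cones of deformed braid complexes, where each strand uses the variable of its link component. Write $G_b$ and $a_b$ for $G$ and $a$ in the box $b$, and $G^\kk$ for $\bigotimes_bG_b^{k_b}$. Write $G_\mu$ and $a_\mu$ for the products over all framing boxes, and $G_\eta$ and $a_\eta$ for those over all disc boxes. Define
\[
\cH(E)=\varinjlim_l H(E\otimes G_\mu^l),\qquad \cH^y(E)=\varinjlim_l H^y(E\otimes G_\mu^l),
\]
with transition maps $E\otimes a_\mu\otimes G_\mu^l$.

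A balanced coloring has type $\lambda_0$ in every box. So by Lemma \ref{lm:values},
\begin{equation}\label{eq:iso}
\text{at $y=0$, every $a_b$ is an isomorphism on every balanced summand over $\K$.}
\end{equation}

\begin{lemma}\label{lm:local}
For every box $b$, the map $a_b$ induces an isomorphism $\cH^y(G^\kk)\to\cH^y(G_b\otimes G^\kk)$. All $\cH^y(G^\kk)$ are torsion-free over $R$.
\end{lemma}

\begin{proof}
Consider the cone at $y=0$ and at stage $l$ of the limit. Below $\Cone(a_b)$, each cable passing through $b$ carries a factor $G^l$, and there is at most one further strand. By Corollary \ref{cor:stable}, the chain objects of these factors combine to maximal objects for the box $b$, in a range of degrees that grows with $l$. These are annihilated by $\Cone(a_b)$. The remaining boxes are uniformly bounded below. So the homology of the cone vanishes in any given homological degree for large $l$. By Lemma \ref{lm:y} the same holds after deforming.

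It follows that $\cH^y(G^\kk)\cong\cH^y(\one)\cong\cH^y(G^{\kk^0})$. The last module is a direct limit of the deformed homologies of split unions of unknots and torus links $T(n,nl')$ with $l'\geq0$. These are free over $R$ by Proposition \ref{prp:free} and the K\"unneth formula.
\end{proof}

\subsection{Relations between the boxes}
The hypothesis on $M$ enters only through the next lemma, apart from ensuring that each $\gamma_i$ meets a disc.

\begin{lemma}\label{lm:relation}
Let $b$ be a framing box and $\lambda$ a partition of its number of strands. There are $d\geq0$ and a closed morphism $\psi\colon\one\to G_\eta^d$, supported in the disc boxes and of the same degree as $\sigma_\lambda\colon\one\to G_b$, such that
\[
\phi=a_\eta^{\otimes d}\otimes\sigma_\lambda-\psi\otimes a_b
\]
induces the zero map $\cH^y(G^\kk)\to\cH^y(G_\eta^d\otimes G_b\otimes G^\kk)$ for every $\kk$.
\end{lemma}

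\begin{proof}
Work in the ring $\mathcal R=\prod_o\K[y]$, where the product runs over the balanced colorings. The polynomials $P(o)$ of a framing box on $\gamma_i$ define a monic polynomial $P_i$ in $Y$ over $\mathcal R\otimes_RA$. It depends only on $i$, because colors and variables $y$ are constant along components. The $j$-th disc box similarly defines $P_{\eta_j}$. Evaluating at $X=\rho_c$ for all $c$ shows that
\[
P_{\eta_j}=\prod_iP_i^{M_{ij}}.
\]
Let $\mathcal B\subset\mathcal R$ be the $R$-subalgebra generated by the elements $p_{kl}$ of the disc boxes. Write $P_i=Y^{r_i}(1+z_{i,1}Y^{-1}+z_{i,2}Y^{-2}+\cdots)$. The $m$-th coefficient of $P_{\eta_j}$ below the leading one is $\sum_iM_{ij}z_{i,m}$ plus an integer polynomial in the $z_{i,m'}$ with $m'<m$. Since $M$ has rank $u$ over $\F$, induction on $m$ gives $z_{i,m}\in\bigoplus_{k<N}\mathcal BX^k$. So the elements $p_{kl}$ of the box $b$ lie in $\mathcal B$.

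By Lemma \ref{lm:values}, the element $\pi_\cS$ belonging to $\sigma_\lambda$ in the box $b$ is therefore a homogeneous polynomial over $R$ in elements $\pi_{\cS'}$ of the disc boxes. Let $d$ bound the degree of this polynomial. In each monomial replace $\pi_{\cS'}$ by $\sigma_{\cS'}$, and add factors $a$ until there are $d$ factors in each disc box. Let $\psi$ be the resulting combination of tensor products. Then $\phi e_o\simeq0$ for every balanced $o$.

Over $\K$, each $H^y(G^\kk)$ splits according to colorings. The unbalanced summands are killed by $a_\mu$, by Lemma \ref{lm:values}. So $\phi$ vanishes on $\cH^y(G^\kk)\otimes\K$. Its target is torsion-free by Lemma \ref{lm:local}, so $\phi$ vanishes over $R$.
\end{proof}

List the morphisms of Lemma \ref{lm:relation} for all pairs $(b,\lambda)$ as $\phi_s\colon\one\to E_s$, $s=1,\dots,p$, so that for each $b$ the partitions appear in increasing order. We shift $E_s$ so that $\phi_s$ has degree zero. Write $\Fib$ for the cone shifted so that it maps to the source. For exponents $e_s\geq1$ put
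\[
Z=\Fib(\phi_p^{\otimes e_p})\otimes\dots\otimes\Fib(\phi_1^{\otimes e_1}).
\]
It comes with a map $Z\to\one$ of degree zero.

\begin{lemma}\label{lm:lift}
Every $z\in\cH^y(\one)$ lifts to $\cH^y(Z)$ for suitable exponents.
\end{lemma}

\begin{proof}
Suppose that $z$ has been lifted to $\cH^y(Z')$, where $Z'$ is the product of the rightmost $s-1$ factors. Consider the functor $E\mapsto\varinjlim_e\cH^y(E_s^e\otimes E)$, with transition maps given by $\phi_s$. It takes cones to long exact sequences, and it vanishes on every $G^\kk$ by Lemma \ref{lm:relation}. As $Z'$ is an iterated cone of shifts of such objects, it vanishes on $Z'$. So some $\phi_s^{\otimes e_s}$ kills the lift, which then lifts further.
\end{proof}

Now set $y=0$. Let $\cN\subset\cK$ consist of the objects $E$ with $E\otimes U\simeq0$ for every web $U$ that is maximal in all disc boxes. This is a thick ideal, and it contains $\Cone(a_b)$ for each disc box $b$. By Corollary \ref{cor:stable},
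\begin{equation}\label{eq:N}
\varinjlim_kH(E\otimes G_\eta^k)=0\qquad\text{for }E\in\cN .
\end{equation}

\begin{lemma}\label{lm:koszul}
For every framing box $b$ and all exponents, $Z\otimes\Cone(a_b)\in\cN$.
\end{lemma}

\begin{proof}
Let $\cN_\lambda$ and $\cN_{>\lambda}$ be the thick ideals generated by $\cN$ together with $\cI_\lambda$, respectively $\cI_{>\lambda}$, in the box $b$. The largest of them is $\cK$ and the smallest is $\cN$. Let $\phi\colon\one\to E_s$ belong to $(b,\lambda)$. We show that
\begin{equation}\label{eq:step}
E=E'\otimes\Cone(a_b)\in\cN_\lambda\quad\Longrightarrow\quad\Cone(\phi)\otimes E\in\cN_{>\lambda}.
\end{equation}
The lemma follows by applying this to the factors of $Z$ from right to left, since $\Cone(\phi^{\otimes e})$ is an iterated extension of the objects $E_s^i\otimes\Cone(\phi)$.

Write $\phi=\sigma-\beta$ with $\sigma=a_\eta^{\otimes d}\otimes\sigma_\lambda$ and $\beta=\psi\otimes a_b$. By Proposition \ref{prp:eigen}, $\sigma\otimes E$ is invertible in the Verdier quotient $\cK/\cN_{>\lambda}$. Hence so is $\sigma^{\otimes e}\otimes E$ for every $e$.

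By Corollary \ref{cor:stable}, $G_b^e\otimes E$ is equivalent to a complex in arbitrarily high degrees when $e$ is large. Since $E$ is bounded, $a_b^{\otimes e}\otimes E\simeq0$ for large $e$. Therefore $\beta^{\otimes e}\otimes E\simeq0$.

In the quotient put $\tau=(\sigma\otimes E)^{-1}\circ(\beta\otimes E)$. Tensoring with $\sigma$ or $\beta$ on the left is a natural transformation of the quotient, so induction on $e$ gives
\[
(\sigma^{\otimes e}\otimes E)\circ\tau^e=\beta^{\otimes e}\otimes E .
\]
Thus $\tau$ is nilpotent, and $\phi\otimes E=(\sigma\otimes E)\circ(1-\tau)$ is invertible in the quotient. This proves \eqref{eq:step}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twist}]
The link $L(\kk^0)$ is an unlink. Its deformed homology contains the class $1\otimes\dots\otimes1$, of degree $t^0q^{-(N-1)\ell}$, whose reduction at $y=0$ has non-zero component at every coloring. By Lemma \ref{lm:local} it determines a class $z\in\cH^y(\one)$ of the same degree. By \eqref{eq:iso}, the reduction $\bar z\in\cH(\one)$ has non-zero component at every balanced coloring.

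Choose $Z$ as in Lemma \ref{lm:lift}. Reducing a lift of $z$ at $y=0$ gives a lift of $\bar z$ to $\cH(Z)$. By Lemma \ref{lm:koszul} and \eqref{eq:N}, the natural map
\[
\varinjlim_kH(Z\otimes G_\eta^k)\longrightarrow\varinjlim_k\cH(Z\otimes G_\eta^k)
\]
is an isomorphism. Composing with $Z\to\one$, we obtain for large $k$ a class in $H(G_\eta^k)$ that has the same image as $\bar z$ in $\varinjlim_k\cH(G_\eta^k)$. By \eqref{eq:iso} its balanced components are non-zero. Finally, apply the maps $a_b$ to move it to $H(G^{\kk^1}\otimes G_\eta^k)$, which is the homology of $L_k$. All maps used have degree zero.
\end{proof}

\section{Surfaces in doubles}

The cables that arise from surfaces have strands in both directions. We first pass to these.

\begin{lemma}\label{lm:remove}
Let $L$ be the union of a framed link $L'$ and $N$ parallel copies of a framed knot. In the framed normalization there is a map of degree zero from the homology of $L$ to that of $L'$, with the following property over $\K$. The summand of a coloring is mapped isomorphically to the summand of its restriction if the $N$ copies have distinct colors, and to zero otherwise.
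\end{lemma}

\begin{proof}
Zip the $N$ copies together at one place, by the foam $\one\to B_{(N)}$ of degree $\binom N2$. Slide the splitting vertices around the knot until they arrive just before the merging vertices. Remove the resulting digons by the cap foam of degree $-\binom N2$. The knot is now labelled $N$ and can be erased by \S\ref{sub:cross}.

The zip vanishes unless the $N$ colors are distinct, and the zip and the cap are invertible on each coloring with distinct colors. The other steps are equivalences. They commute with dots on $L'$ and on the thin edges just before the merging vertices.
\end{proof}

In the setting of Section \ref{sec:twist}, define $L'_k$ like $L_k$, but with $r_i$ copies of $\gamma_i$ in each direction. Let $\ell'$ be its number of components. It has writhe $0$, so the two normalizations agree.

\begin{corollary}\label{cor:mixed}
Suppose that $M$ has rank $u$ over $\F$, and let $c$ be a color. For large $k$ there is a class in $H(L'_k)$ of degree $t^0q^{-(N-1)\ell'}$ whose component at the constant coloring $c$ is non-zero.
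\end{corollary}

\begin{proof}
Renumber the colors so that $c=1$. Divide the copies of each $\gamma_i$ in $L_k$ into $r_i$ bundles of $N$ adjacent strands. Starting with the class of Theorem \ref{thm:twist}, do the following on each bundle, whose dots we call $x_1,\dots,x_N$.
\begin{enumerate}
\item Multiply by $\prod_{2\leq i<j\leq N}(x_i-\rho_j)$.
\item Use an annulus to create two oppositely oriented parallel copies between the first and second strands, with the positively oriented one next to the second strand.
\item Remove that copy and the strands $2,\dots,N$ by Lemma \ref{lm:remove}.
\end{enumerate}
The result lies in $H(L'_k)$. Each bundle raises the degree by $(N-1)(N-2)$ and lowers the number of components by $N-2$, so the degree is as claimed.

Consider a coloring of $L_k$ that contributes to the constant coloring $1$. It gives color $1$ to $\delta$ and to the first strand of each bundle. The annuli have color $1$, so by (3) the other strands of a bundle carry the colors $2,\dots,N$ in some order. By (1), the $i$-th strand then has color $i$. So exactly one coloring contributes. It is balanced, and its contribution is non-zero.
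\end{proof}

\begin{proposition}\label{prp:class}
Under the hypotheses of Theorem \ref{thm:main}, for every color $c$ there is a class in $H(K)$ of degree $t^0q^{(N-1)(2g-1)}$ whose component at $c$ is non-zero.
\end{proposition}

\begin{proof}
Draw $W$ with dotted circles, spanned by disjoint discs $\eta_j$, and a framed link $\gamma$; see \cite{GS} for the handle calculus used here. Orient $\gamma$. We may assume that it meets all discs positively. To arrange this, add for each $j$ a new dotted circle and a cancelling $2$-handle that passes once positively through both the new disc and $\eta_j$. Sliding over this handle trades each negative intersection with $\eta_j$ for a positive intersection with the new disc. The matrix $M$ is the cellular boundary map. Since $H_2(W;\F)=0$, its rank over $\F$ is the number $u$ of $2$-handles.

The double $DW$ is obtained from $W$ by attaching $2$-handles along $0$-framed meridians of $\gamma$, then $3$-handles and a $4$-handle. Move the ball containing $K$ into the $0$-handle. By general position, the surface $\Sigma$ can be moved off the $3$- and $4$-handles, and made to meet each $2$-handle in parallel copies of the core.

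The algebraic numbers of these copies form a cellular cycle. The rows of $M$ are independent over $\Q$ and the meridians miss the discs, so the algebraic number for each $\gamma_i$ is zero. Hence $\Sigma$ contains $r_i$ copies of that core with each orientation. After finger moves, $r_i\geq1$. The copies of the meridians form a $0$-framed unlink $\delta$ that misses the discs.

Delete all these core discs from $\Sigma$. What remains is a connected surface $\Sigma'$ in the $1$-handlebody, running from $L_0'$ to $K$, with $\chi(\Sigma')=1-2g-\ell'$. Twisting along $\eta_j$ is induced by a diffeomorphism of the $1$-handlebody that is supported in a $1$-handle, so we may replace $L'_0$ by $L'_k$ for any $k$. Erasing the dotted circles embeds the $1$-handlebody in $B^4$. Then $\Sigma'$ becomes a connected cobordism from $L_k'$ to $K$ in $S^3\times[0,1]$.

Apply its map to the class of Corollary \ref{cor:mixed}. The image has quantum degree
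\[
-(N-1)\ell'-(N-1)\chi(\Sigma')=(N-1)(2g-1).
\]
Its component at $c$ is non-zero by \S\ref{sub:col}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $DW$ has an orientation-reversing diffeomorphism, Proposition \ref{prp:class} also applies to the mirror image $\bar K$.

(1) Extending the field does not change the $j_i$, so assume that $\F$ is infinite. A generic linear combination $z$ of the classes of Proposition \ref{prp:class} has all $N$ components non-zero. Then $z,Xz,\dots,X^{N-1}z$ are independent over $\K$. Hence
\[
j_i\leq(N-1)(2g-1)+2(i-1),
\]
that is, $s^i_f(K)\leq2(N-1)g$. The lower bound follows from $s^i_f(K)=-s_f^{N+1-i}(\bar K)$.

(2) Fix a color $c$. A cocycle representing the class for $K$ defines an $A$-linear chain map $q^{1-N}A\to C(K)$ of degree zero. Dualizing the corresponding map for $\bar K$ gives an $A$-linear chain map $C(K)\to q^{1-N}A$ of degree zero. The composite is multiplication by an element of $A$ of degree zero, which is a scalar. Both maps are isomorphisms on the $c$-summand of homology over $\K$, so the scalar is non-zero.
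\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spheres}]
For doubles this is Theorem \ref{thm:main}. If $X$ has no $1$-handles, turn it upside down. If it has no $3$-handles, it is the union of a contractible $2$-handlebody $W$ and a $4$-handle. The ball and the surface can be moved off the $4$-handle, so they lie in $W\subset DW$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:knots}]
(1) The exterior of a ribbon disc is a $2$-handlebody. Gluing it upside down to the $0$-trace of $K$ gives a closed manifold without $1$-handles and with Euler characteristic $2$. This is a homotopy sphere, and $K$ bounds the core of the $2$-handle of the trace.

(2) Capping off the trace of the link with $3$-handles and a $4$-handle again gives a homotopy sphere without $1$-handles in which $K$ bounds a disc.

(3) A strongly negative amphichiral knot has an involution $\iota$ that induces a free orientation-reversing involution of its $0$-surgery. Kawauchi \cite{Kaw} observed that the knot bounds a disc in the union of its $0$-trace and the associated twisted $I$-bundle. Levine \cite{Lev} showed that this manifold does not depend on the knot.

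For the unknot, $\iota$ acts on $S^2\times S^1$ by a reflection and the antipodal map. The twisted $I$-bundle is then an $S^2$-bundle over the M\"obius band, and the closed manifold is an $S^2$-bundle over $\mathbb{RP}^2$. A vector bundle of rank $3$ over a surface has a nowhere vanishing section. So this manifold is the double of a disc bundle $W$ over $\mathbb{RP}^2$. This is a $2$-handlebody, and $H_2(W;\F)=0$ when $\chr\F\neq2$. Satellites with slice pattern bound discs in a neighborhood of the given disc. Now apply Theorem \ref{thm:main}.
\end{proof}

\section{Questions}

Our argument does not cover every homotopy $4$-sphere. For a general handle decomposition with both $1$- and $3$-handles, the rows of $M$ are dependent and the proof of Lemma \ref{lm:relation} breaks down.

\begin{question}
For $N\geq3$, does Theorem \ref{thm:main} hold for surfaces in every homotopy $4$-sphere?
\end{question}

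The characteristic enters only through the rank of $M$. If $\gamma$ is the $(p,1)$-curve in $S^1\times S^2$, then $M=(p)$, the twisted knots are the torus knots $T(p,pk+1)$, and the rank drops exactly in characteristic $p$. This fits the computations in \cite{Sch}, where twisted Whitehead doubles of $T(2,3)$ and $T(3,4)$ behave exceptionally in characteristics $2$ and $3$. We do not know whether Theorem \ref{thm:main} itself can fail when $W$ is only rationally acyclic.

\begin{question}
Is $s^2_{\mathfrak{sl}_3}$ non-zero on some satellite, with slice pattern, of a strongly negative amphichiral knot?
\end{question}

\end{document}
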